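# Optimal explicit subspace-evasive sets, and list recovery with linear list size

Claude

*Autonomous unpublished manuscript*

**Abstract.** For constant $r$ and $\varepsilon$, and over every finite field, we construct an explicit set of $q^{(1-\varepsilon)n}$ points in $\mathbb F_q^n$ that meets every $r$-dimensional affine subspace in at most $\lfloor r/\varepsilon\rfloor+1$ points. This matches the probabilistic method and settles, for constant parameters, a problem raised by Guruswami and by Dvir and Lovett. The best previous explicit bound was $O(\min\{r\log(r/\varepsilon),r^2\}/\varepsilon)$.

We then construct explicit codes of rate $R$ over a constant alphabet that are list recoverable in polynomial time from a $1-R-\varepsilon$ fraction of errors. For input lists of size $\ell$, the output list size is $O((\ell/\varepsilon)\log^2(2+R/\varepsilon))$. This is linear in $\ell$, and optimal apart from the squared logarithm.

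## 1. Introduction

Logarithms are base 2. A set or code is *explicit* if it has an injective encoder that runs in deterministic polynomial time. Parameters such as $r,\varepsilon,\ell,L$ are constants, and running times may depend on them arbitrarily. The constants hidden in bounds on rates and list sizes are absolute.

### 1.1 Previous results

**Subspace-evasive sets.** A set $X\subseteq\mathbb F_q^n$ is *$(r,c)$-evasive* if every affine subspace of dimension at most $r$ contains at most $c$ of its points. The notion goes back to Pudlák and Rödl [PR04].

A random set of size $q^{(1-\varepsilon)n}$ is $(r,O(r/\varepsilon))$-evasive. This order is optimal when $r$ is large in terms of $\varepsilon$ [BS, SuT24]. Guruswami [Gur11] asked for explicit constructions. Dvir and Lovett [DL12] obtained $c=(r/\varepsilon)^r$ and left open the problem of reaching the probabilistic bound. The bound of Ben-Aroya and Shinkar [BS] is also exponential in $r$.

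The current record is due to Brakensiek, Chen, Cheraghchi, Goyal, Guruswami, Putterman and Zhang [BCC+26]. For constant $r$ and $\varepsilon$, they obtain
$$c=O\big(\min\{r\log(r/\varepsilon)/\varepsilon,\ r^2/\varepsilon\}\big).$$

**List recovery.** A code $C\subseteq\Sigma^n$ is *$(\rho,\ell,L)$-list recoverable* if, for all lists $\Lambda_1,\dots,\Lambda_n\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords miss at most $\rho n$ of the lists. Here $x$ *misses* $\Lambda_i$ if $x_i\notin\Lambda_i$.

Brakensiek, Chen, Putterman and Zhang [BCPZ26] showed that the optimal rate over large alphabets is
$$R^*=\frac{L+1-\ell}{L}-\frac{L+1}{L}\rho ,\tag{1}$$
and asked for explicit codes approaching it. At rate $R$ and radius $1-R-\varepsilon$, formula (1) forces $L+1\ge(\ell-R)/\varepsilon$. Random codes achieve $L=O(\ell/\varepsilon)$.

Linear and additive codes need $L\ge\ell^{\Omega(R/\varepsilon)}$ [CZ25, LMS25, LS25]. Explicit additive codes achieve $(\ell/(R+\varepsilon))^{O(1+R/\varepsilon)}$ [BCDZ25], also over constant alphabets [JS25, GGH26].

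The first explicit codes with nearly optimal list size were deduced in [BCC+26] from their evasive sets. In the standard reduction the list lies in a subspace of dimension $O(\ell/\varepsilon)$, so those sets give $L=O(\ell\varepsilon^{-2}\log(\ell/\varepsilon))$. At constant rate, even optimal evasive sets give only $O(\ell/\varepsilon^2)$ by this route.

### 1.2 New results

**Theorem 1 (evasive sets).** For every $\varepsilon\in(0,1)$ and $r_0\ge1$ there is $n_*$ with the following property. For every finite field $\mathbb F_q$ and every $n\ge n_*$, there is a set $X\subseteq\mathbb F_q^n$ with $|X|\ge q^{(1-\varepsilon)n}$ such that
$$|X\cap U|\le\lfloor r/\varepsilon\rfloor+1$$
for every affine subspace $U$ of every dimension $r\le r_0$.

Given an irreducible polynomial over $\mathbb F_q$ of a prescribed degree at most $n$, encoding, inverting the encoder and testing membership take deterministic time $\mathrm{poly}(n,\log q)$.

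The irreducible polynomial can be found deterministically in time $\mathrm{poly}(n,p,\log q)$, where $p$ is the characteristic [Sho90].

**Theorem 2 (list recovery).** For all $R>0$, $0<\varepsilon\le1-R$ and $\ell\ge1$, there is an explicit infinite family of $(1-R-\varepsilon,\ell,L)$-list recoverable codes of rate at least $R$, with
$$L=O\!\left(\frac{\ell}{\varepsilon}\log^2\Big(2+\frac R\varepsilon\Big)\right).$$
The alphabet has size $(2\ell)^{\mathrm{poly}(1/\varepsilon)}$, and the list can be found in deterministic polynomial time.

The proofs give two further results.

**Theorem 3 (lossless expansion).** For all $\alpha\in(0,1/2]$ and $L$, there is an explicit infinite family of codes over a constant alphabet, of rate $\Omega(\alpha)$, with the following property. Any $s\le L$ codewords show at least $(1-\alpha)s$ distinct symbols per coordinate on average.

This rate does not depend on $L$. It is optimal up to a constant factor, by the Singleton bound and the case $s=2$.

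**Theorem 4 (the exact bound, over large alphabets).** Fix $\ell\le L$, a radius $\rho$, a rate $0<R<R^*$ and a block length $n$. There is $g$ such that, for all large $m$, there is a $(\rho,\ell,L)$-list recoverable code in $(\{0,1\}^{gm})^n$ of rate at least $R$ that can be encoded in deterministic time $\mathrm{poly}(m)$.

**Limitations.** Our thresholds on the length are enormous, and we do not treat $r$ or $\ell$ growing polynomially with $n$. In Theorem 2 the exponent of the running time depends on the parameters, and we do not know how to remove the squared logarithm. Theorem 4 needs an alphabet that is huge compared with the block length, and it comes without a decoder.

### 1.3 The idea and its sources

Our starting point is the compressive sensing scheme of Gupta, Indyk, Price and Rachlin [GIPR12]. They hash objects into several arrays using an error-correcting code. The decoder sees a list of occupied buckets in each array, which is a list recovery instance. The danger is that buckets of different objects combine into spurious objects. Their key observation is that this cannot happen when objects carry *distinguishable features*, such as the mass and centroid of a star. Later sparse recovery schemes use artificial tags for the same purpose [GLPS17, LNNT16].

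Linear codes fail through the same kind of recombination. Together with $x$, $x+v$ and $x+v'$, they contain $x+v+v'$. We therefore attach to each message short features that recombinations cannot all reproduce. In [GIPR12] the features and their distinguishability are assumptions about the input. We have to construct the first and prove the second.

1. **Algebraic features (§2).** A generic polynomial map in a constant number of variables over a huge field works as well as a random function, and it can be written down explicitly. This gives Theorems 1 and 4.
2. **Distinguishability (§3–4).** We show that constant-size views of a codeword tell apart most members of any bounded set of codewords. The overlap of the views does not depend on the size of the set. This gives Theorem 3.
3. **Local features (§5).** Attaching a feature to each view gives Theorem 2.

Step 1 combines the random algebraic method [Buk15], applied to evasive sets in [SuT24], with the classical replacement of generic coefficients by rapidly growing powers (see [Str74], and [ShT20] for codes). Step 3 uses the symbol redistribution of Alon, Edmonds and Luby [AEL95]. It is also close in spirit to the use of local evasive sets in [BCC+26].

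## 2. Algebraic features

Fix integers $w>h\ge1$. A *template* with $e$ parameters and $s\ge2$ points is a polynomial map $\Gamma$ with integer coefficients. It takes $e$ variables to an $s$-tuple of points with $w$ coordinates each. It is *admissible* if
$$e<w+(s-1)h.\tag{2}$$
For a field $K$, a set $X\subseteq K^w$ *avoids* $\Gamma$ if no tuple in $\Gamma(K^e)$ consists of $s$ distinct points of $X$.

Condition (2) is the condition under which a random subset of density $|K|^{-h}$ avoids $\Gamma$ after a few deletions. The next proposition makes that argument explicit.

**Proposition 5.** For every finite family of admissible templates there are constants $D_0$ and $m_0$ with the following property. Let $K=\mathbb F_q(\theta)$ have degree $m\ge m_0$ over any finite field $\mathbb F_q$. Then there is an injective map
$$\mathrm{Enc}:\mathbb F_q^{(w-h)(m-D_0)}\to K^w$$
whose image avoids every template in the family. Given the minimal polynomial of $\theta$, encoding, inversion and membership testing take time $\mathrm{poly}(m,\log q)$.

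*Proof.* Put $k=w-h$, and let $s_*$ be the largest number of points in a template. Let $\mathcal M$ be the set of monomials of degree less than $s_*$ in $k$ variables, and put $T=h|\mathcal M|$. A coefficient array $Z=(Z_\mu)_{\mu\in\mathcal M}$, with $Z_\mu\in K^h$, defines a feature map
$$f_Z:K^k\to K^h,\qquad f_Z(x)=\sum_{\mu\in\mathcal M}\mu(x)Z_\mu .$$
Call $(Z,x)\in K^{T+k}$ *bad* if some template takes a value consisting of distinct points $(x_1,z_1),\dots,(x_s,z_s)$ on the graph of $f_Z$, with $x_1=x$.

*Step 1: bad pairs have few parameters.* Suppose that $\Gamma(y)$ witnesses that $(Z,x)$ is bad. The points $x_a=x_a(y)$ are distinct. For each $a$, a product of $s-1$ affine functions is nonzero at $x_a$ and vanishes at all the other points. Hence the matrix $(\mu(x_a))_{a,\mu}$ has rank $s$. Choose a set $\mathcal B$ of $s$ monomials whose minor $\delta(y)$ is nonzero.

Apply Cramer's rule to the equations $f_Z(x_a(y))=z_a(y)$. It expresses the $sh$ entries of $(Z_\mu)_{\mu\in\mathcal B}$ in terms of $y$ and the remaining $T-sh$ entries $Z'$. Thus, with $u=T+k$,
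$$(Z,x)=\Big(\frac{P_1}{\delta},\dots,\frac{P_u}{\delta}\Big)(y,Z').$$
Here $P_1,\dots,P_u,\delta$ are integer polynomials that depend only on $(\Gamma,\mathcal B)$. They have $v=e+T-sh$ variables, and (2) says exactly that $v<u$.

*Step 2: one polynomial vanishes on all bad pairs.* Let $d_0$ bound the degrees of these polynomials, and let $p$ be the characteristic. On polynomials over $\mathbb F_p$ of degree at most $d$ in $u$ variables, consider the linear map
$$\Psi\mapsto\delta^d\,\Psi(P_1/\delta,\dots,P_u/\delta),$$
where denominators are cleared formally. Its domain has dimension $\binom{d+u}{u}$. Its image has dimension at most $\binom{dd_0+v}{v}$.

Since $v<u$, the map has a nonzero kernel for some $d$ that does not depend on $p$. We find a nonzero kernel element by solving a linear system of constant size.

Multiply these kernel elements over all the finitely many pairs $(\Gamma,\mathcal B)$. The product is a nonzero polynomial $\Psi(Z,x)$ over $\mathbb F_p$ that vanishes on every bad pair. Its degree is less than a constant $D_0$ independent of the field.

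*Step 3: explicit coefficients.* Take $m_0=D_0^T+1$. Number the entries of $Z$ from $1$ to $T$, and set
$$Z^*_i=\theta^{D_0^{\,i-1}}.$$
Regard $\Psi$ as a polynomial in $x$, and take one of its nonzero coefficients, which is a polynomial in $Z$. The substitution $Z_i\mapsto t^{D_0^{i-1}}$ keeps its monomials distinct. The result is therefore a nonzero polynomial in $t$ of degree less than $D_0^T<m$, and it cannot vanish at $\theta$. So $\psi(x)=\Psi(Z^*,x)$ is a nonzero polynomial of degree less than $D_0$.

*Step 4: explicit deletion.* Identify messages with vectors $x^0\in K^k$ whose coordinates lie in the $\mathbb F_q$-span of $\theta^{D_0},\dots,\theta^{m-1}$. The grid
$$x^0+\{1,\theta,\dots,\theta^{D_0-1}\}^k$$
has side $D_0$, so it contains a point where $\psi\ne0$. Let $x$ be the first such point, and output $(x,f_{Z^*}(x))$.

The pair $(Z^*,x)$ is not bad, so the image avoids every template. The message can be read from the high-order coefficients of $x$. Membership is tested by reading the message and encoding it again. The whole procedure uses a constant number of operations in $K$. ∎

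**Proof of Theorem 1.** The case $r=0$ is trivial. For $1\le r\le r_0$, put $c_r=\lfloor r/\varepsilon\rfloor+1$, so that $r/c_r<\varepsilon$. Choose integers $h,w$ with
$$\max_r\, r/c_r<h/w<\varepsilon .$$
Multiplying $h$ and $w$ by a common large integer, we may assume that
$$rw+(c_r+1)r<c_rh\qquad(1\le r\le r_0).\tag{3}$$
For each $r$, take the template whose $c_r+1$ points are
$$v_0+\sum_{j=1}^r\lambda_{aj}v_j\qquad(a=0,\dots,c_r).$$
Its parameters are the vectors $v_0,\dots,v_r$ and the scalars $\lambda_{aj}$, so $e=(r+1)w+(c_r+1)r$. It is admissible by (3).

Apply Proposition 5 with $m=\lfloor n/w\rfloor$. Embed $K^w\cong\mathbb F_q^{wm}$ in $\mathbb F_q^n$ by padding with zeros, and let $X$ be the image of the encoder.

Any $c_r+1$ distinct points of $X$ in an $r$-dimensional affine $\mathbb F_q$-subspace would be a value of the template. So there are no such points. Finally, $h/w<\varepsilon$ gives $(w-h)(m-D_0)\ge(1-\varepsilon)n$ for all large $n$, independently of $q$. ∎

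**Proof of Theorem 4.** Choose $g$ and $h$ so that $w=gn$ satisfies $1-R^*<h/w<1-R$. Take $K=\mathbb F_{2^m}$, and view $K^w$ as $(K^g)^n$.

Consider $L+1$ words that each miss at most $\rho n$ lists. For each word and coordinate, record either a miss or the position of the symbol in the list. There are finitely many possible records.

Each record defines a template. Its parameters are the entries of the lists and the symbols at missed positions, so $e\le w(\ell+(L+1)\rho)$. Condition (2) therefore follows from
$$\frac hw>1-R^*=\frac{\ell-1+(L+1)\rho}{L}.$$
Proposition 5 gives a code that avoids all these templates. Its rate is $(1-h/w)(1-D_0/m)$, which is at least $R$ for large $m$. ∎

## 3. A precode

For a set $S$ of words, write $S_i=\{x_i:x\in S\}$. Expectations over coordinates and vertices are uniform. The rest of the paper uses three known facts.

Let $\omega$ generate $\mathbb F_q^*$, with $q>\sigma n_0$. The *$\sigma$-folded Reed–Solomon code* evaluates polynomials of degree less than $k\le\sigma n_0$ at $1,\omega,\dots,\omega^{\sigma n_0-1}$. It groups consecutive values into $n_0$ symbols of $\mathbb F_q^\sigma$.

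**Fact A [GK16].** Let $V$ be an $\mathbb F_q$-subspace of this code, of dimension $r\le\sigma$. Then
$$\sum_{i=1}^{n_0}\dim\{x\in V:x_i=0\}\le\frac{rk}{\sigma-r+1}.$$

**Fact B [GR08, GW13].** Fix $\gamma>0$, $\ell'$, and a constant $\sigma$ that is large enough in terms of them. Suppose $k\le(1-\gamma)\sigma n_0$. Given lists of size at most $\ell'$, all codewords that miss at most $\gamma n_0/4$ lists can be found in deterministic time $\mathrm{poly}(q)$.

**Fact C (standard; see [Alo21]).** For every $\lambda\in(0,1)$ there is $\Delta\le(2/\lambda)^{O(1)}$ with the following property. For all large $n$, one can construct in polynomial time a $\Delta$-regular multigraph on $n$ vertices whose normalized adjacency matrix $A$ satisfies $\|A-J\|\le\lambda$. Here $J$ is the averaging operator.

We first turn Theorem 1 into a high-rate code that is weakly expanding.

**Lemma 6.** Let $1/\gamma\ge10$ and $L$ be integers, and let $b$ be a sufficiently large constant in terms of them. For all large $N$ there is an explicit code $W\subseteq(\{0,1\}^b)^N$, of rate at least $1-4\gamma$, with the following properties.

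- **(a)** Every $S\subseteq W$ with $1\le|S|\le L$ satisfies $\mathbb E_i|S_i|\ge1+\frac{\gamma^3}{8}(|S|-1)$.
- **(b)** Given lists of size at most $L$, all codewords that miss at most $\gamma^2N/32$ lists can be found in polynomial time.

*Proof.* Put $\ell'=4L/\gamma$ and $L'=\ell'+1$. Fix $\sigma\ge4L/\gamma$ large enough for Fact B. Let $q=2^v$ be the least power of two with $q\ge N$, and set
$$n_1=\Big\lceil\frac{\sigma v}{(1-\gamma)b}\Big\rceil,\qquad n_0=\lfloor N/n_1\rfloor,\qquad k=\lfloor(1-\gamma)\sigma n_0\rfloor .$$
For large $N$ we have $q>\sigma n_0$ and $n_0n_1\ge N/2$.

*Outer code.* Take $X\subseteq\mathbb F_q^k$ from Theorem 1, with $\varepsilon=\gamma$ and $r_0=L$. Encode it with the folded Reed–Solomon code.

Let $S$ be a set of $s\le L$ outer codewords, and let $V$ be the span of their differences. Theorem 1 gives $r:=\dim V\ge\gamma(s-1)$. By Fact A, the projection of $V$ to a coordinate has average dimension at least
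$$r\Big(1-\frac{(1-\gamma)\sigma}{\sigma-L}\Big)\ge\frac{\gamma r}{2}.$$
The projection to coordinate $i$ has dimension at most $|S_i|-1$. Hence
$$\mathbb E_i(|S_i|-1)\ge\frac{\gamma^2}{2}(s-1).\tag{4}$$

*Inner code.* Put $B=bn_1=\Theta(\log N)$. We construct $I\subseteq(\{0,1\}^b)^{n_1}$ with $|I|\ge2^{(1-\gamma)B}\ge q^\sigma$, such that every $S\subseteq I$ of size $2\le s\le L'$ satisfies
$$\mathbb E_i(|S_i|-1)\ge\frac\gamma2(s-1).\tag{5}$$

A set of $s$ words is specified by its equality pattern in each coordinate and its distinct symbols. So at most $(L')^{L'n_1}\,2^{B+\gamma(s-1)B/2}$ sets of size $s$ violate (5).

Keep each word with probability $2^{-u}$, where $u=\lfloor\gamma B\rfloor-1$, making these choices $L'$-wise independently. The expected number of kept words is $2^{B-u}$. The expected number of violating sets that are kept entirely is at most
$$2^{B-u}\cdot L'\cdot(L')^{L'n_1}\,2^{2-\gamma B/2}\le2^{B-u-1},$$
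for large $b$ and $N$. So for some outcome, deleting one word from each such set leaves at least $2^{B-u-1}\ge2^{(1-\gamma)B}$ words.

The choices can be made using the first $u$ bits of the values of a random polynomial of degree less than $L'$ over $\mathbb F_{2^B}$. Exhaustive search then finds $I$ in time $2^{O(L'B)}=\mathrm{poly}(N)$.

*Concatenation.* Encode each outer symbol with $I$, and pad with zeros to length $N$. The rate is at least $(1-\gamma)^3-o(1)\ge1-4\gamma$. Property (a) follows from (4), (5) and $n_0n_1\ge N/2$.

For (b), find by brute force, in each inner block, all words of $I$ that miss at most $\gamma n_1/4$ lists. Any set $S$ of $s\le L'$ such words satisfies
$$\gamma s/2\le\mathbb E_i|S_i|\le L+\gamma s/4 ,$$
so $s\le\ell'$. As $L'=\ell'+1$, each block yields at most $\ell'$ words.

A codeword that misses at most $\gamma^2N/32$ lists has more than $\gamma n_1/4$ misses in at most $\gamma n_0/4$ blocks. Hence Fact B finds it. We discard the candidates that are not in $X$ or that miss too many lists. ∎

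## 4. Making codewords locally distinguishable

The next lemma is the combinatorial core of Theorem 2. Suppose a random partition merges a noticeable fraction of the points of a set. Then a few independent copies of it collapse some subset almost completely. The number of copies needed does not depend on the size of the set.

**Lemma 7.** Let $0<\alpha\le1/2$, $M\ge4$ and $\kappa\ge12\alpha^{-1}\log^2M$. Let $P$ be a random partition of a finite set $S_0$, with fewer than $(1-\alpha)|S_0|$ parts in expectation. Then there is $S\subseteq S_0$, of size $s\ge2$, with the following property.

Draw independent copies $P_1,\dots,P_\kappa$ of $P$. Join two points of $S$ if they share a part in some $P_j$. The expected number of components of this graph on $S$ is at most $1+2s/M$.

*Proof.* Put $\eta=1/\log M$, so that $M^{-\eta}=1/2$. Define
$$\Phi(a)=(1-\alpha)a+\alpha a^{1-\eta}.$$
Let $p(A)$ be the expected number of parts of $P$ that meet $A$. Since $p(S_0)<\Phi(|S_0|)$, there is a minimal nonempty $S\subseteq S_0$ with $p(S)<\Phi(|S|)$. Its size $s$ is at least 2, because $\Phi(1)=1$.

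*Every cut of $S$ is often crossed.* Let $A$ be a nonempty proper subset of $S$, of size $a$. Let $Z\le a$ be the number of parts of $P$ that meet both $A$ and $S\setminus A$. By minimality,
$$\mathbb EZ=p(A)+p(S\setminus A)-p(S)\ge\alpha\big(a^{1-\eta}+(s-a)^{1-\eta}-s^{1-\eta}\big)\ge\alpha a\,(a^{-\eta}-s^{-\eta}).\tag{6}$$
The last step uses $(s-a)^{1-\eta}\ge(s-a)s^{-\eta}$.

*Components grow.* Fix $x\in S$ and put $A_0=\{x\}$. Let $A_j$ consist of the points of $S$ that share a part of $P_j$ with some point of $A_{j-1}$. These sets increase, and they lie in the component of $x$. For $1\le a\le s$, define the nonnegative potential
$$\psi(a)=\begin{cases}a^{-\eta}-s^{-\eta}&\text{if }a\le M,\\0&\text{if }a>M.\end{cases}$$
By convexity in $t$, and because $1-2^{-\eta}\ge\eta/2$, we have
$$(1+t)^{-\eta}\le1-\eta t/2\qquad(0\le t\le1).\tag{7}$$

Condition on $A_{j-1}=A$, of size $a$. If $\psi(a)=0$, the potential stays zero. Otherwise $a<s$ and $a^{-\eta}\ge1/2$. Each crossing part adds a new point, so $|A_j|\ge a+Z$. By (7) and (6),
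$$\mathbb E\,\psi(|A_j|)\le a^{-\eta}\Big(1-\frac{\eta\,\mathbb EZ}{2a}\Big)-s^{-\eta}\le\Big(1-\frac{\alpha\eta}{4}\Big)\psi(a).$$
Iterating gives $\mathbb E\,\psi(|A_\kappa|)\le e^{-\alpha\eta\kappa/4}\le M^{-4}$.

By (7), every nonzero value $\psi(a)$ is at least $a^{-\eta}-(a+1)^{-\eta}\ge\eta/(4M)$. Markov's inequality now gives
$$\Pr[\psi(|A_\kappa|)\neq0]\le\frac{4\log M}{M^3}\le\frac1M .$$
So with probability at least $1-1/M$, the component $C_x$ of $x$ either equals $S$ or has more than $M$ points.

The number of components is at most
$$1+\sum_{x\in S}\frac{\mathbf 1[C_x\ne S]}{|C_x|}.$$
Each summand has expectation at most $2/M$. ∎

**Views.** Fix $\gamma$ and $L$ as in Lemma 6, and fix $\alpha\in(0,1/2]$. Put
$$M=64/\gamma^3,\qquad\kappa=\lceil12\alpha^{-1}\log^2M\rceil .\tag{8}$$
Take a graph on $[n]$ from Fact C with $\lambda=1/(\kappa ML^{L\kappa})$. Let $\Delta'$ be its degree, and put $D=(\Delta')^{\kappa-1}$. The graph has $N=nD$ walks $e=(e_1,\dots,e_\kappa)$, counted with edge multiplicities. Use these walks to index the coordinates of the code $W$ of Lemma 6.

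For each vertex $u$ and each $j\in[\kappa]$, exactly $D$ walks have $e_j=u$. Assign them to the *slots* $(j,1),\dots,(j,D)$ of $u$. The *view* of $x\in W$ at $u$ is the word
$$x[u]\in(\{0,1\}^b)^{[\kappa]\times[D]}$$
that holds $x_e$ in each slot assigned to $e$. Write $S[u]=\{x[u]:x\in S\}$.

Each coordinate of $x$ occupies exactly $\kappa$ slots in total. Note that $\kappa$ does not depend on $L$, and $D$ does not depend on $b$.

**Lemma 8.** Every $S_0\subseteq W$ with $|S_0|\le L$ satisfies $\mathbb E_u|S_0[u]|\ge(1-\alpha)|S_0|$.

*Proof.* Suppose not. Let $P^u$ be the partition of $S_0$ according to the view at $u$. Apply Lemma 7 to $P^u$, with $u$ uniform, and let $S$ be the resulting set, of size $s\ge2$.

For vertex sets $U_1,\dots,U_\kappa$ and a uniform walk $e$,
$$\Big|\Pr[e_j\in U_j\text{ for all }j]-\prod_j\frac{|U_j|}{n}\Big|\le\kappa\lambda .$$
Indeed, the probability equals $\langle\mathbf 1,\Pi_1A\Pi_2\cdots A\Pi_\kappa\mathbf 1\rangle$ in the normalized inner product, where $\Pi_j$ restricts to $U_j$. Replacing one factor $A$ by $J$ changes this by at most $\lambda$.

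There are at most $L^L$ partitions of $S_0$. So the law of $(P^{e_1},\dots,P^{e_\kappa})$ is within total variation distance $L^{L\kappa}\kappa\lambda=1/M$ of the law of $\kappa$ independent copies.

If $x[e_j]=y[e_j]$ for some $j$, then $x_e=y_e$. Hence $|S_e|$ is at most the number of components that $P^{e_1},\dots,P^{e_\kappa}$ induce on $S$. That number never exceeds $s$, so
$$\mathbb E_e|S_e|\le1+\frac{2s}M+\frac sM\le1+\frac{6(s-1)}M<1+\frac{\gamma^3}{8}(s-1).$$
This contradicts Lemma 6(a). ∎

**Proof of Theorem 3.** Take $\gamma=1/10$, and encode $x\in W$ as $(x[u])_{u\in[n]}$. The rate is at least $0.6/\kappa=\Omega(\alpha)$. Lemma 8 gives the expansion. ∎

## 5. Local features: proof of Theorem 2

### 5.1 Parameters

Put $\tau=R+\varepsilon$ and $\gamma=1/\lceil10\tau/\varepsilon\rceil$. Then $\gamma\le1/10$ and $\varepsilon/11\le\tau\gamma\le\varepsilon/10$. Take $\alpha=1/2$ in (8), so that $\kappa=O(\log^2(2+R/\varepsilon))$. Set
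$$L_0=\Big\lfloor\frac{\ell}{\tau\gamma}\Big\rfloor+1,\qquad L_1=\Big\lfloor\frac{4\kappa\ell}{\tau\gamma}\Big\rfloor+1,\qquad L=4L_1,$$
$$\beta=\frac{\gamma}{8\kappa},\qquad\beta_0=\min\Big\{\frac\beta4,\frac{\gamma^2}{32}\Big\}.$$
Thus $L=O(\kappa\ell/\varepsilon)$, as the theorem requires. Next choose the following constants, in order.

- $D$ is as in §4 for these $\gamma,L,\alpha$. A view has $t=\kappa D$ slots.
- $Q$ is the least power of two with $Q\ge(2\ell)^{1/(\tau\gamma)}$.
- $\Delta$ is the degree in Fact C for $\lambda_0=\tau\gamma\sqrt{\beta_0}$. Thus $\Delta=\mathrm{poly}(1/\varepsilon)$.
- $b$ is a sufficiently large multiple of $\kappa/\gamma$, and $f=\gamma b/\kappa$.
- $m$ is the least multiple of $\Delta$ with $(1+\gamma)b\le\tau(1-3\gamma)\,m\log Q$.

For large $b$, the minimality of $m$ gives
$$m\log Q\le\frac{(1+\gamma)b}{\tau(1-4\gamma)}\le\frac{2b}{\tau}.\tag{9}$$

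### 5.2 Two objects of constant size

Both objects below are shown to exist by a random choice, and are then found by exhaustive search.

**The block code.** A *block* is an element of $\{0,1\}^b\times(\{0,1\}^f)^\kappa$. It has one data field and $\kappa$ feature fields, which take $(1+\gamma)b$ bits in all. A *table* $\Lambda$ is a sequence of $m$ subsets of $[Q]$, each of size $\ell$. There are at most $Q^{\ell m}$ tables.

Let $G$ be an injection from blocks to $[Q]^m$. Let $\mathrm{Dec}(\Lambda)$ be the set of blocks whose image under $G$ agrees with $\Lambda$ in at least $\tau(1-\gamma)m$ positions.

**Claim 9.** For some $G$, every table satisfies $|\mathrm{Dec}(\Lambda)|<L_0$.

*Proof.* Fix $\Lambda$. The fraction of $[Q]^m$ with the required agreement is at most
$$2^m(\ell/Q)^{\tau(1-\gamma)m}\le Q^{-\tau(1-2\gamma)m}.$$
There are at most $Q^{\tau(1-3\gamma)m}$ blocks. So for a uniformly random injection, the probability that some $L_0$ blocks all have this agreement is at most $Q^{-\tau\gamma mL_0}<Q^{-\ell m}$. Take a union bound over tables. ∎

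Fix such a $G$. Let $\mathrm{Dec}_j(\Lambda)$ be the projection of $\mathrm{Dec}(\Lambda)$ onto the data field and the $j$th feature field.

**The feature map.** Consider a map $\varphi:(\{0,1\}^b)^t\to(\{0,1\}^f)^t$, whose coordinates are indexed by slots. Suppose each slot $i$ is given a table $\Lambda_i$. Call $y\in(\{0,1\}^b)^t$ *consistent* with these tables if
$$(y_i,\varphi(y)_i)\in\mathrm{Dec}_j(\Lambda_i)$$
for all but at most $\beta t$ of the slots $i=(j,d)$.

**Claim 10.** For some $\varphi$, every choice of tables has fewer than $L_1$ consistent words.

*Proof.* Choose the values of $\varphi$ independently and uniformly, and fix the tables. A witness that a word $y$ is consistent has three parts:

- a set of $\lfloor\beta t\rfloor$ exempt slots;
- an element of the relevant set $\mathrm{Dec}_j(\Lambda_i)$ for every other slot;
- the values of $y$ in the exempt slots.

There are at most $2^tL_0^t2^{b\beta t}$ possible witnesses. Each one determines $y$, and is valid with probability at most $2^{-f(1-\beta)t}$. We have $b\beta=f/8$ and $\beta\le1/8$. So for large $b$, the expected number of consistent words is at most
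$$(2L_0)^t\,2^{-3ft/4}\le2^{-ft/2}.$$

The consistency events of distinct words are independent. Therefore the probability that at least $L_1$ words are consistent is at most
$$2^{-ftL_1/2}<2^{-2b\ell t/\tau}\le Q^{-\ell mt},$$
by the choice of $L_1$ and (9). Take a union bound over the at most $Q^{\ell mt}$ choices of tables. ∎

This union bound is over input lists, and not over subspaces that contain the output list. That is what saves a factor of $1/\varepsilon$ over the standard reduction to evasive sets.

### 5.3 The code

Let $N=nD$ be large, and let $W$ and its views be as in §4. Encode $x\in W$ in three steps.

1. **Attach features.** Compute $\varphi(x[u])$ for each vertex $u$. For each walk $e$, form a block $B_e(x)$ with data field $x_e$. Its $j$th feature field is the entry of $\varphi(x[e_j])$ in the slot $(j,d)$ assigned to $e$.
2. **Encode the blocks.** Replace each $B_e(x)$ by $G(B_e(x))\in[Q]^m$.
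3. **Redistribute the symbols.** Take a $\Delta$-regular graph on $N$ vertices from Fact C, with parameter $\lambda_0$ and normalized adjacency matrix $H$. In its bipartite double cover, identify the left vertices with the walks. Index the $m$ symbols of block $e$ by pairs consisting of an edge at $e$ and a number $z\in[m/\Delta]$. For each right vertex $v$ and each $z$, the output coordinate $(v,z)$ holds the $\Delta$ symbols with number $z$ on the edges at $v$.

This map is injective and computable in polynomial time. The alphabet has size $Q^\Delta=(2\ell)^{\mathrm{poly}(1/\varepsilon)}$. By (9), the rate is at least
$$\frac{(1-4\gamma)b}{m\log Q}\ge\frac{\tau(1-4\gamma)^2}{1+\gamma}\ge\tau(1-9\gamma)\ge R .$$

### 5.4 List size and decoding

Fix input lists of size at most $\ell$. Project them onto the individual symbols in $[Q]$, and pad each projection to size $\ell$. This gives a table $\Lambda^e$ for each walk $e$.

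Call $x\in W$ a *solution* if its encoding agrees with at least a $\tau$ fraction of the input lists. Call a walk $e$ *bad for $x$* if $B_e(x)\notin\mathrm{Dec}(\Lambda^e)$.

**Few walks are bad.** Let $x$ be a solution. Let $g(v)$ be the fraction of numbers $z$ for which coordinate $(v,z)$ agrees with its list. Then $\mathbb Eg\ge\tau$. The encoded block $e$ agrees with $\Lambda^e$ in at least a fraction $(Hg)(e)$ of its positions. Also
$$\mathbb E_e\big((Hg)(e)-\mathbb Eg\big)^2\le\lambda_0^2 .$$
By Chebyshev's inequality, the fraction of walks that are bad for $x$ is at most $\lambda_0^2/(\tau\gamma)^2=\beta_0$.

**Most views are consistent.** At each vertex $u$, give every slot the table of the walk assigned to it. These tables do not depend on $x$. If at most $\beta t$ slots of $u$ hold walks that are bad for $x$, then $x[u]$ is consistent with the tables at $u$.

A uniform slot of a uniform vertex holds a uniform walk, and $\beta_0\le\beta/4$. By Markov's inequality, each solution has a consistent view at a fraction at least $3/4$ of the vertices.

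**There are fewer than $L$ solutions.** Suppose that $S$ is a set of $L$ solutions. By Claim 10, at every vertex $u$,
$$|S[u]|\le(L_1-1)+\#\{x\in S:x[u]\text{ is not consistent}\}.$$
Average over $u$ and apply Lemma 8 with $\alpha=1/2$:
$$\frac L2\le\mathbb E_u|S[u]|\le L_1-1+\frac L4=\frac L2-1 .$$
This is a contradiction. So the code is $(1-R-\varepsilon,\ell,L)$-list recoverable.

**Decoding.** Compute each set $\mathrm{Dec}(\Lambda^e)$ by brute force, and keep only the data fields. This gives input lists for $W$ of size less than $L_0\le L$. Every solution misses at most $\beta_0N\le\gamma^2N/32$ of them. By Lemma 6(b), we can find in polynomial time a set that contains all solutions. We encode each of its members and keep those with agreement at least $\tau$. This completes the proof of Theorem 2. ∎
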